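\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fp}{\mathfrak p}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Well-posedness below $L^2$ forces integrability]{Well-posedness below $L^2$ forces integrability\\ for cubic NLS systems}
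\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The cubic Schr\"odinger equation on the line is well-posed in $H^s$ for all $s>-\frac12$. We show that such a theorem cannot hold without integrability in the class of Hamiltonian, gauge-invariant cubic Schr\"odinger systems. Every non-integrable system in this class, focusing or defocusing, is ill-posed in $H^s(\R)$ and in the modulation spaces $M^{s,2}_p(\R)$ for every $s<0$. The failure is one of uniqueness: two sequences of Schwartz solutions whose initial data have the same limit converge strongly to different functions.
\end{abstract}

\maketitle

\section{Introduction}

Our subject is the family of cubic Schr\"odinger systems
\begin{equation}\tag{NLS}\label{nls}
i\partial_tu+\partial_x^2u=\cN(u):=\{u,u,u\},\qquad u:\R\times\R\to\C^n .
\end{equation}
The triple product $\{a,b,c\}\in\C^n$ is linear and symmetric in $a$ and $c$, is antilinear in $b$, and satisfies $\la\{a,b,c\},d\ra=\la c,\{b,a,d\}\ra$. These are exactly the flows of the Hamiltonians $\int|\partial_xu|^2+\frac12F(u)\,dx$, where $F(a)=\la\cN(a),a\ra$ is a real quartic form invariant under $a\mapsto e^{i\theta}a$. We impose no sign condition on $F$.

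Such a system is \emph{integrable} when its triple product obeys the Jordan identity
\begin{equation}\tag{J}\label{J}
\{a,b,\{x,y,z\}\}=\{\{a,b,x\},y,z\}-\{x,\{b,a,y\},z\}+\{x,y,\{a,b,z\}\}.
\end{equation}
This is Svinolupov's criterion for the existence of higher symmetries \cite{Sv}, and it singles out the systems with Lax pairs constructed by Fordy and Kulish \cite{FK}. It always holds when $n=1$. For the standard model of two coupled waves,
\begin{equation}\label{two}
i\partial_tu_j+\partial_x^2u_j=\bigl(g_{j1}|u_1|^2+g_{j2}|u_2|^2\bigr)u_j,\qquad g_{12}=g_{21},
\end{equation}
it holds only if $g_{12}=0$ or $g_{11}=g_{12}=g_{22}$, in agreement with \cite{ZS}.

For $n=1$, Harrop-Griffiths, Killip, and Vi\c san \cite{HKV} proved global well-posedness in $H^s(\R)$ for all $s>-\frac12$. Haque, Killip, Vi\c san, and Zhang \cite{HKVZ} showed that equicontinuity of orbits transfers this theorem, and its mKdV counterpart, to modulation spaces with $0\le s<\frac32-\frac1p$. These are defined by the norms
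\[
\|f\|_{M^{s,2}_p}=\bigl\|\la m\ra^s\|\widehat f\|_{L^2([m-\frac12,m+\frac12))}\bigr\|_{\ell^p_m(\mathbb Z)},
\]
so that $H^s=M^{s,2}_2$. Both papers use integrability to go beyond the reach of contraction mappings. We prove that for \eqref{nls} this is unavoidable.

\begin{theorem}\label{T:main}
Suppose that \eqref{J} fails. Fix $s<0$, $\varepsilon>0$, and a Schwartz function $f$. Then there exist $u_0$ with $\|u_0-f\|_{M^{s,2}_1}\le\varepsilon$ and two sequences $u^{0,J}$, $u^{1,J}$ of Schwartz solutions to \eqref{nls} such that, as $J\to\infty$,
\begin{enumerate}
\item[(i)] $u^{0,J}(0)\to u_0$ and $u^{1,J}(0)\to u_0$ in $M^{s,2}_1(\R)$;
\item[(ii)] $u^{0,J}\to u^0$ and $u^{1,J}\to u^1$ in $C([0,1];H^s(\R))$;
\item[(iii)] there is no $T>0$ for which $u^0=u^1$ on $[0,T]$.
\end{enumerate}
\end{theorem}

As $M^{s,2}_1$ embeds in every $M^{s,2}_p$, we obtain the exact Sobolev threshold for each non-integrable system.

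\begin{theorem}\label{T:Main}
Suppose that \eqref{J} fails. Then \eqref{nls} is well-posed in $H^s(\R)$ if and only if $s\ge0$. More precisely, if $s<0$, $1\le p<\infty$, and $T>0$, then there is no nonempty open subset of $M^{s,2}_p(\R)$ on which the solution map extends continuously from Schwartz data to a map into $C([0,T];M^{s,2}_p(\R))$.
\end{theorem}

For example, take $g_{11}=g_{22}=1$ in \eqref{two}. The threshold is $s=-\frac12$ when $g_{12}=0$, and it jumps to $s=0$ for every small $g_{12}\neq0$.

By (ii), the orbits in Theorem~\ref{T:main} form a precompact subset of $H^s$. They are bounded, equicontinuous, and tight, and there is no norm inflation. What fails is the identification of the limit, which is the ingredient that \cite{HKVZ} imports from \cite{HKV}.

We do not prove the converse statement that \eqref{J} implies well-posedness below $L^2$; for $n=1$ this is the theorem of \cite{HKV}. Nor do we treat systems of mKdV type.

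\subsection{Prior work}
Tsutsumi's proof \cite{Ts} of global well-posedness for $s\ge0$ uses only Strichartz estimates and mass conservation, so it covers all of \eqref{nls}. For $s<0$, the scalar solution map is not uniformly continuous on bounded sets \cite{CCT03,KPV01}. As \cite{HKV} shows, this does not preclude continuity. Norm inflation for the scalar equation occurs only for $s\le-\frac12$; see the discussion in \cite{HKV}.

A priori bounds below $L^2$ were first obtained without integrability in \cite{CCT08,KT07}. Conservation laws for all $s>-\frac12$ were found in \cite{KVZ,KT18}, and were adapted to modulation spaces in \cite{HKVZ,OW}. Recently Ifrim, Martinez, and Tataru \cite{IMT} proved global small-data $H^s$ bounds, for all $s>-\frac12$, for a class of non-integrable defocusing scalar equations with nonlocal cubic nonlinearities. They point out that local well-posedness in these spaces is unavailable outside the integrable case. Their class differs from ours. For \eqref{nls}, Theorem~\ref{T:Main} answers the corresponding question in the negative.

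Our mechanism is the one proposed by Lorenz \cite{Lo} for fluids: errors pass from smaller to larger scales in times that form a convergent series. It has been analyzed in discrete models \cite{MR}, and cascades from infinite frequency underlie recent non-uniqueness constructions for Navier--Stokes \cite{CP,HQSZ}. In particular, \cite{HQSZ} also passes to the limit in finite cascades whose data differ at the finest scale.

Several other ingredients have precedents. Counter-propagating waves in defocusing coupled equations are known to be unstable \cite{FMMW}. We detect such instabilities with a dispersion function, as in \cite{Pe}. We use multiphase geometric optics \cite{CDS}, carried to high order as in Grenier's method \cite{Gr}. Section~\ref{S:io} is in the spirit of control by fast oscillations \cite{AS}.

\subsection{Methods}
Suppose that a packet $w$, boosted to a large frequency $N$, passes through a slow wave $v$. To leading order, it replaces $v$ by $e^{-iQ(w)/N}v$, where
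\begin{equation}\label{Q}
Q(w):=\int_\R\{w(x),w(x),\,\cdot\,\}\,dx
\end{equation}
is a Hermitian matrix. The identity \eqref{J} says precisely that all these rotations are symmetries of the equation. When it fails, they can transmit information.

The rotation is polynomially small in $N$, while a packet that is small in $H^s$ can have mass equal to only a small power of its frequency. We therefore need solutions that amplify perturbations by an arbitrarily large power of their own size. Section~\ref{S:inst} constructs them, with matching upper and lower bounds, for every irreducible system with $n\ge2$. Section~\ref{S:io} uses the failure of \eqref{J} to make these solutions respond to a rotation and record the response in $Q$.

Section~\ref{S:link} justifies the collision law. The estimates there remain valid after the fast packet has left the linear regime, when we no longer know how it evolves. Section~\ref{S:ill} assembles a chain in which each packet triggers a much slower one.

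\subsection{Notation}
We write $\la a,b\ra=b^*a$ on $\C^n$ and $\Box=i\partial_t+\partial_x^2$. The symbol $\|\cdot\|$ denotes the $L^2(\R)$ norm or an operator norm. Matrices carry the Hilbert--Schmidt inner product, norm $|\cdot|$, and trace $\tr$. Operators on matrices have trace $\Tr$, and $\ad X=[X,\cdot\,]$.

Fix a smooth even function $0\le\chi\le1$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Put $P_{\le B}=\chi(-i\partial_x/B)=1-P_{>B}$. The Galilei boost
\begin{equation}\label{boost}
(\cG_{N,t_*}w)(t,x)=e^{iNx-iN^2(t-t_*)}w\bigl(t,x-2N(t-t_*)\bigr)
\end{equation}
preserves solutions. We call $2N(t-t_*)$ its \emph{center}.

The letter $C$ denotes constants that depend only on the triple product and may change from line to line. There will also be large parameters $k\ge10$ and $K$. Statements involving a large number $R$ are asserted for $R$ sufficiently large in terms of $k$ and $K$. It is important that the exponent in $R^C$ never depends on $k$ or $K$.

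\section{Preliminaries}

\subsection{The triple product and its symmetries}
The form $\Theta(a,b,c,d)=\la\{a,b,c\},d\ra$ is invariant under $a\leftrightarrow c$ and under $b\leftrightarrow d$, and its conjugate is $\Theta(b,a,d,c)$. Define a linear operator $D$ on matrices by $D(ab^*)c=\{a,b,c\}$. Then
\[
\tr\bigl(D(ab^*)cd^*\bigr)=\Theta(a,b,c,d),
\]
so $D$ is self-adjoint and preserves Hermitian matrices. Put $\Gamma=D(I)$.

Let $\fs$ be the space of Hermitian matrices $H$ for which $\ad H$ commutes with $D$. By polarization, $H\in\fs$ if and only if
\begin{equation}\label{TH}
T_H(a):=i\bigl(2\{Ha,a,a\}-\{a,Ha,a\}-H\{a,a,a\}\bigr)
\end{equation}
vanishes identically, that is, if and only if the group $e^{i\theta H}$ commutes with $\cN$. Let $\fp$ be the orthogonal complement of $\fs$ in the Hermitian matrices. The complexifications satisfy $[\fs_\C,\fs_\C]\subset\fs_\C$ and $[\fs_\C,\fp_\C]\subset\fp_\C$. The identity \eqref{J} says that the range of $D$ lies in $\fs_\C$.

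If a subspace of $\C^n$ is invariant under every $D(A)$, then so is its orthogonal complement, and the symmetries of $\Theta$ show that the system decouples. If \eqref{J} fails, then it fails for one of the irreducible subsystems, and it suffices to prove Theorem~\ref{T:main} for that subsystem. \emph{From now on, the system is irreducible and \eqref{J} fails.} In particular, $n\ge2$.

\begin{lemma}\label{L:trace}
$\Tr(\ad A\circ D\circ\ad B)=\tr\bigl((\Gamma A+A\Gamma-2D(A))B\bigr)$.
\end{lemma}

\begin{proof}
Let $e_{jl}=e_je_l^*$ be the matrix units. The symmetry $b\leftrightarrow d$ gives
\[
\sum_{j,l}\tr\bigl(e_{lj}D(Xe_{jl}Y)\bigr)=\sum_{j,l}\Theta(Xe_j,Y^*e_l,e_l,e_j)=\tr\bigl(D(X)Y\bigr).
\]
Apply this to each of the four terms of $[B,[A,e_{jl}]]$.
\end{proof}

\begin{lemma}\label{L:B0}
There is $B_0\in\fp$ with $|B_0|=1$ and $D(B_0)\notin\fs$.
\end{lemma}

\begin{proof}
Suppose that $D\fp\subset\fs$. Let $B\in\fp$, let $X=D(B)$, and let $X_j$ be an orthonormal basis of $\fs$. The operators $\ad B$ and $D\circ\ad X$ are self-adjoint. The first has vanishing $\fs\fs$ block and the second has vanishing $\fp\fp$ block. Since $D[B,X_j]=[X,X_j]$, we get
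\[
\Tr(\ad B\circ D\circ\ad X)=2\Re\sum_j\bigl\la D[X,X_j],[B,X_j]\bigr\ra=2\sum_j\bigl|[X,X_j]\bigr|^2\ge0 .
\]
By Lemma~\ref{L:trace},
\begin{equation}\label{ric}
2|D(B)|^2\le\tr\bigl((\Gamma B+B\Gamma)D(B)\bigr).
\end{equation}
As $\tr(BD(B))=0$, this forces $D(B)=0$ whenever $\Gamma B+B\Gamma$ is a multiple of $B$.

Elements of $\fs$ commute with $\Gamma$. Hence a Hermitian $B$ supported on the off-diagonal blocks joining two eigenspaces of $\Gamma$ lies in $\fp$, and so $D(B)=0$. By self-adjointness, every $D(A)$ then preserves the eigenspaces of $\Gamma$. By irreducibility, $\Gamma$ is scalar. Now \eqref{ric} gives $D\fp=0$, which implies \eqref{J}.
\end{proof}

\subsection{Approximate solutions and polynomial bounds}
Except in Section~\ref{S:inst}, time intervals have length at most one. Set
\[
\|u\|_{S^\sigma}=\|u\|_{L^\infty H^\sigma}+\|\Box u\|_{L^1H^\sigma},\qquad S=S^0 .
\]
The Strichartz, local smoothing, and maximal function estimates (see \cite{KPV91}), combined with Duhamel's formula, read
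\begin{equation}\label{lin}
\|u\|_{L^4L^\infty\cap L^6L^6}+\bigl\||\partial_x|^{1/2}u\bigr\|_{L^\infty_xL^2_t}\lesssim\|u\|_S,\qquad
\|u\|_{L^4_xL^\infty_t}\lesssim\|u\|_{S^{1/4}}.
\end{equation}
In particular,
\begin{equation}\label{kato}
\|\la x\ra^{-1}P_{>B}u\|_{L^2_{t,x}}\lesssim B^{-1/2}\|u\|_S .
\end{equation}

We call $u\in S$ a \emph{$\nu$-solution} if $\|\Box u-\cN(u)\|_{L^1L^2}\le\nu$. Let $\|f\|_{\Sigma^l}=\|f\|_{H^l}+\|\la x\ra^lf\|$. We say that $f$ has \emph{size $R$} if $\|f\|_{\Sigma^l}\le R^{l+1}$ for $0\le l\le k$.

\begin{lemma}\label{L:poly}
Let $\Box u=\cN(u)+E$ and $l\ge1$. Suppose that $\|u(t_0)\|_{\Sigma^j}+\|E\|_{L^1\Sigma^j}\le R^{j+1}$ for $0\le j\le l$, with $R$ large in terms of $l$. Then $\|u\|_{L^\infty\Sigma^l}\le R^{C(l+1)}$. In particular, a solution that has size $R$ at one time has size $R^C$ throughout the interval.
\end{lemma}

\begin{proof}
By persistence of regularity, a priori bounds suffice. The mass identity gives $\|u\|\le R$. By Gagliardo--Nirenberg, the energy $\mathcal E$ satisfies
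\[
\|\partial_xu\|^2\le2\mathcal E+C\|u\|^6,\qquad |\partial_t\mathcal E|\lesssim(1+\|u\|^2)\|\partial_xu\|\|E\|_{H^1}.
\]
Hence $\|u\|_{S^1}\le R^C$. For $2\le j\le l$, the Leibniz rule, \eqref{lin}, and interpolation give
\[
\|\partial_x^j\cN(u)\|_{L^2_{t,x}}\lesssim_j\|u\|_{L^4_xL^\infty_t}^2\|\partial_x^ju\|_{L^\infty_xL^2_t}
+\!\!\sum_{\substack{j_1+j_2+j_3=j\\ j_i<j}}\prod_i\|u\|_{S^{j_i}}\lesssim_j\|u\|_{S^1}^2\|u\|_{S^{j-1/2}}.
\]
Since $\|u\|_{S^{j-1/2}}^2\lesssim\|u\|_{S^j}\|u\|_{S^{j-1}}$, we obtain $\|u\|_{S^j}\lesssim_jR^{j+1}+R^C\|u\|_{S^{j-1}}$. This yields the $H^l$ bound. Finally,
\[
\partial_t\|\la x\ra^lu\|\lesssim_l\|\la x\ra^{l-1}\partial_xu\|+\|E\|_{\Sigma^l}\lesssim_l\|u\|_{\Sigma^l}+\|E\|_{\Sigma^l},
\]
and Gronwall's inequality completes the proof.
\end{proof}

\subsection{The linearized flow}
Let $\cV_Uz=2\{U,U,z\}+\{U,z,U\}$, and let $\cL_U(t,\tau)$ be the real-linear propagator of $\Box z=\cV_Uz$ on $L^2$. As $\cV_U$ is symmetric for the real inner product, the transpose of the propagator is
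\begin{equation}\label{sympl}
\cL_U(t,\tau)^{\mathsf T}=-i\,\cL_U(\tau,t)\,i .
\end{equation}
Given an interval $I$ and $\Lambda\ge1$, write $\Lambda_{t,\tau}=\Lambda^{|t-\tau|/|I|}$.

\begin{lemma}\label{L:stab}
Suppose that $\|\cL_U(t,\tau)\|\le R\Lambda_{t,\tau}$ on an interval $I'\subset I$.

(a) If $\delta:=\int_{I'}\|\cV'(t)-\cV_U(t)\|\,dt\le\frac1{2R}$, then the propagator $\cL'$ of $\Box z=\cV'z$ satisfies $\|\cL'(t,\tau)-\cL_U(t,\tau)\|\le2\delta R^2\Lambda_{t,\tau}$.

(b) Let $U$ and $u$ be $\nu$-solutions with $|U|\le R$, and let $z=u-U$. If $\|z(t_0)\|\le\eta$ and $\nu\le\eta\le R^{-7}\Lambda^{-1}$, then
\begin{gather*}
\|z\|_S+\int_{I'}\|\cV_u-\cV_U\|\,dt\le R^C\Lambda\eta,\\
\|z(t)-\cL_U(t,t_0)z(t_0)\|\le R^C(\Lambda\nu+\Lambda^2\eta^2).
\end{gather*}
\end{lemma}

\begin{proof}
Part (a) follows by summing the Dyson series; it holds on intervals of any length. For (b), write $\Box z=\cV'z+E$, where $\cV'=\int_0^1\cV_{U+\theta z}\,d\theta$ and $\|E\|_{L^1L^2}\le2\nu$. As long as $\|z\|_S\le R^{-3}$, the bound \eqref{lin} allows us to apply (a) with $\delta\lesssim R\|z\|_S$. This gives $\|z\|_{L^\infty L^2}\lesssim R\Lambda\eta$ and then $\|z\|_S\lesssim R^3\Lambda\eta$, which closes the bootstrap. The other bounds follow from \eqref{lin} and (a).
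\end{proof}

\begin{definition}
A Schwartz solution $U$ has \emph{type $(\Lambda,R)$} on $I=[t_-,t_+]$ if $U(t)$ has size $R$ and $\|\cL_U(t,\tau)\|\le R\Lambda_{t,\tau}$ for all $t,\tau\in I$.
\end{definition}

This property is preserved when $I$ is shortened. By Gronwall's inequality,
\begin{equation}\label{length}
\|\cL_U(t_+,t_-)\|\ge2\quad\text{implies}\quad|I|\ge R^{-5}.
\end{equation}
The next two lemmas show that amplification takes place in a bounded part of phase space and is insensitive to distant waves.

\begin{lemma}\label{L:loc}
Let $U$ have type $(\Lambda,R)$, let $d\ge1$, and let $\mathsf P$ be either $P_{>d}$ or $1_{|x|>d}$. Then
\[
\|\cL_U(t,\tau)\mathsf P\|+\|\mathsf P\cL_U(t,\tau)\|\le2+R^Cd^{-1/3}\Lambda_{t,\tau}.
\]
\end{lemma}

\begin{proof}
Put $\|f\|_w=\|\la x\ra^{-1}e^{it\partial_x^2}f\|_{L^2([-1,1]\times\R)}$. Since $\la x\ra|U|^2\le R^C$, the formula
\[
\cL_U(t,\tau)f=e^{i(t-\tau)\partial_x^2}f-\int_\tau^t\cL_U(t,t')\,i\,\cV_{U(t')}e^{i(t'-\tau)\partial_x^2}f\,dt'
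\]
gives $\|\cL_U(t,\tau)f\|\le\|f\|+R^C\Lambda_{t,\tau}\|f\|_w$. The symbol $e^{-it\xi^2}\chi(\xi/B)$ has $C^1$ norm $O(B)$ for $B\ge1$. Together with \eqref{kato}, this yields
\[
\|f\|_w\lesssim B^{-1/2}\|f\|+B\|\la x\ra^{-1}f\|.
\]
Take $B=d^{2/3}$ for the spatial cutoff, and use \eqref{kato} directly for $P_{>d}$. The bound on $\mathsf P\cL_U$ follows from \eqref{sympl}.
\end{proof}

\begin{lemma}\label{L:far}
Let $U$ have type $(\Lambda,R)$ on $I$, with $\Lambda\le R^{k/10}$. Let $p_1,p_2$ be solutions of size $R$ with $\int_I\|p_j\|_{L^\infty}^2dt\le1$, and let $\tilde p_1,\tilde p_2$ be boosts of them. Suppose that on $I'\subset I$ the origin and the two centers are at mutual distance at least $d\ge R^C$. Then $U'=U+\tilde p_1+\tilde p_2$ is an $R^{-k}$-solution on $I'$. Moreover, for $t,\tau\in I'$ and any matrix $X$ with $|X|\le1$,
\[
\|\cL_{U'}(t,\tau)-\cL_U(t,\tau)\|+\|\cL_U(t,\tau)X\tilde p_j(\tau)\|\le R^C\bigl(1+d^{-1/3}\Lambda_{t,\tau}\bigr).
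\]
The same holds with one boosted solution in place of two.
\end{lemma}

\begin{proof}
A function of size $R$ has $L^2\cap L^\infty$ norm $O_k(R^{k+1}d^{1-k})\le R^{-2k}$ on $\{|x|>d/2\}$. This proves the first claim and, with Lemma~\ref{L:loc}, the bound involving $X$. It also shows that $\cV_{U'}=\cV_U+\mathcal W+O(R^{-k})$, where $\mathcal W=1_{|x|>d/2}\cV_{\tilde p_1+\tilde p_2}$ satisfies $\int\|\mathcal W\|\,dt\lesssim1$.

Let $\Delta(t,\tau)$ be the norm of the difference between the propagators for $\cV_U+\mathcal W$ and $\cV_U$. Let $e(t,\tau)=1+R^Cd^{-1/3}\Lambda_{t,\tau}$. Duhamel's formula and Lemma~\ref{L:loc} give
\[
\Delta(t,\tau)\lesssim\Bigl|\int_\tau^te(t,t')\|\mathcal W(t')\|\bigl[e(t',\tau)+\Delta(t',\tau)\bigr]dt'\Bigr|.
\]
Since $R^Cd^{-1/3}\le1$, we have $e(t,t')e(t',\tau)\le3e(t,\tau)$. Hence $\Delta\lesssim e$ by Gronwall's inequality. Lemma~\ref{L:stab}(a) takes care of the term $O(R^{-k})$.
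\end{proof}

\section{An instability common to all coupled systems}\label{S:inst}

This section uses only that the system is irreducible and that $n\ge2$. Its goal is the following.

\begin{proposition}\label{P:base}
Let $M$ be large in terms of $k$ and $K$, and let $M\le\Lambda\le M^K$. There is a solution $U$ of type $(\Lambda,M^C)$ on an interval $[t_-,t_+]$ of length at most $1/M$ such that $\|\cL_U(t_+,t_-)\|\ge\Lambda/4$.
\end{proposition}

\subsection{An unstable family of streams}

\begin{lemma}\label{L:streams}
There exist $b_1,\dots,b_m\in\C^n$ and real numbers $v_\ell,\omega_\ell$ such that $\Omega:=2D(\sum b_\ell b_\ell^*)$ satisfies $\Omega b_\ell=\omega_\ell b_\ell$ and
\[
\mathsf d(\lambda):=\det\Bigl(1+2\sum_\ell(\lambda-2v_\ell-\ad\Omega)^{-1}\ad(b_\ell b_\ell^*)D\Bigr)
\]
has a zero with $\Im\lambda>0$.
\end{lemma}

\begin{proof}
Call a positive definite matrix $\rho$ \emph{admissible} if it commutes with $\Omega=2D(\rho)$. Let $\Pi_x$ be the spectral projections of $\ad\Omega$, and let $\mathfrak c$ be the commutant of $\Omega$. We claim that for some admissible $\rho$ the polynomial
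\begin{equation}\label{poly}
\det\Bigl(1+2\sum_x\ad(Z_x)\Pi_xD\Bigr),\qquad Z_x\in\mathfrak c,
\end{equation}
has a zero.

Suppose not. Then $\sum_x\ad(Z_x)\Pi_xD$ is always nilpotent. Polarizing the trace of its square gives, for every admissible $\rho$,
\begin{equation}\label{nil}
\Tr\bigl(\ad(Z)\Pi_xD\,\ad(Z')\Pi_{x'}D\bigr)=0\qquad\text{for all }Z,Z'\in\mathfrak c .
\end{equation}
Taking $Z=Z'=\Omega$, we find that
\begin{equation}\label{off}
(1-\Pi_0)D(1-\Pi_0)=0 .
\end{equation}
By the symmetries of $\Theta$, this has the following consequence.
\begin{itemize}
\item[($*$)] $\Theta$ vanishes on four eigenvectors of $\Omega$ unless at least three of the four eigenvalues coincide.
\end{itemize}

\emph{Case 1: $\Gamma=rI$.} The range of $D$ contains non-scalar matrices, so $D$ has a traceless Hermitian eigenvector $Z$ with eigenvalue $\mu\ne0$. For any such $Z$ and small $\epsilon\neq0$, the matrix $I+\epsilon Z$ is admissible, and $1-\Pi_0$ projects onto the range of $\ad Z$. By \eqref{off} and Lemma~\ref{L:trace}, $2(r-\mu)|Z|^2=0$. Thus the spectrum of $D$ lies in $\{0,r\}$, and so $D$ is semidefinite. Then \eqref{off} implies $(1-\Pi_0)D=0$. This says that $Z$ commutes with every $D(A)$, contradicting irreducibility.

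\emph{Case 2: $\Gamma=\sum r_lE_l$ has at least two distinct eigenvalues.} Apply ($*$) with $\rho=I$. The block $E_jD(E_i)E_l$ vanishes unless $i\in\{j,l\}$. Since $\sum D(E_i)=\Gamma$, for $i\ne l$ we have
\[
Y_{il}:=E_iD(E_i)E_l=-E_iD(E_l)E_l .
\]
Fix $i$. By the implicit function theorem, there is a smooth curve $\rho_\epsilon=I+\epsilon E_i(\epsilon)$, where $E_l(\epsilon)$ denotes the spectral projection of $D(\rho_\epsilon)$ for the eigenvalues near $r_l$. Each $\rho_\epsilon$ is admissible, so ($*$) gives $\tr(D(E_i(\epsilon))E_l(\epsilon))=0$. The derivative $\dot E_l$ at $\epsilon=0$ is the sum over $j\ne l$ of the blocks $E_lD(E_i)E_j/(r_l-r_j)$ and their adjoints. Therefore
\[
0=\tr\bigl(\dot E_iD(E_l)\bigr)+\tr\bigl(D(E_i)\dot E_l\bigr)=-\frac{4|Y_{il}|^2}{r_i-r_l}.
\]
Hence $D(E_i)=r_iE_i$ for all $i$.

It follows that $\rho=\sum c_iE_i$ is admissible for any $c_i>0$. Choose these numbers so that the $c_ir_i$ are distinct and contain no three-term progression. Let $e_a$ and $f$ run over orthonormal bases of the ranges of $E_i$ and $E_l$, respectively, with $i\ne l$. Apply \eqref{nil} with $x=0$, $x'=2c_ir_i-2c_lr_l$, $Z=e_ae_b^*$, and $Z'=e_be_a^*$. Summing over $a$ and $b$ gives
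\[
0=\sum_{a,b,f}\bigl\la[e_ae_b^*,\Pi_0D(e_bf^*)],D(e_af^*)\bigr\ra=|Y_{il}|^2-\sum_{a,b,c,f}|\Theta(e_a,f,e_b,e_c)|^2 .
\]
As $Y_{il}=0$, this and ($*$) show that the eigenspaces of $\Gamma$ decouple. This contradiction proves the claim.

Now take a zero $(Z_x)$ of \eqref{poly}, and write $Z_x=X_x/i+X_x'/(i-1)$ with Hermitian $X_x,X_x'\in\mathfrak c$. Fix $c$ so that all $X_x+c$ and $X_x'+c$ are positive. For small $\delta>0$, split $\rho$ into the pieces $\delta(X_x+c)$, the pieces $\delta(X_x'+c)$, and a positive remainder. Assign to these the values $2v=-x$, $2v=\delta-x$, and $2v=1/\delta$, respectively. Each piece is a sum of matrices $bb^*$ with $b$ an eigenvector of $\Omega$. This defines $b_\ell$ and $v_\ell$.

As $\delta\to0$, the function $\mathsf d(\delta\mu)$ converges, locally uniformly in $\Im\mu>0$, to \eqref{poly} evaluated at $X_x/\mu+X_x'/(\mu-1)$. The limit vanishes at $\mu=i$ and tends to $1$ at infinity. Hurwitz's theorem completes the proof.
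\end{proof}

Fix these streams once and for all. To suppress self-interaction, we split each into $L=\lceil\exp\sqrt{\log M}\,\rceil$ weaker ones. Thus $L=M^{o(1)}$, while $L$ exceeds every fixed power of $\log M$. For $j=(\ell,p)$ with $1\le p\le L$, put $a_j=L^{-1/2}b_\ell$ and $\omega_j=\omega_\ell$. Choose $\zeta_j\in[v_\ell,v_\ell+1/L]$ so that
\begin{equation}\label{nonres}
\varrho_\beta:=\sum_j\beta_j\zeta_j^2-\Bigl(\sum_j\beta_j\zeta_j\Bigr)^2\quad\text{satisfies}\quad|\varrho_\beta|\ge L^{-6|\beta|_1}
\end{equation}
for each $\beta\in\mathbb Z^{mL}$ with $\sum\beta_j=1$ that is not a coordinate vector.

A random choice works. Indeed, such a $\beta$ has a negative entry, and $\varrho_\beta$ is quadratic in the corresponding $\zeta_j$, with leading coefficient at most $-2$. The probability of failure is therefore $\lesssim\sum_{q\ge3}(2mL)^qL^{1-3q}\ll1$. Note that \eqref{nonres} implies $|\zeta_j-\zeta_l|\ge L^{-C}$ for $j\ne l$.

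On $(\C^n)^{mL}$ with the Euclidean norm, define a real-linear operator $\cA$ by
\[
i(\cA z)_j=(\Omega-\omega_j)z_j+2D(X)a_j,\qquad X=\sum_l(z_la_l^*+a_lz_l^*).
\]
Complexify by treating $z_j$ and $z_j^*$ as independent. For $\kappa\in\R$, put $\cA(\kappa)=\cA-2i\kappa\zeta$, where $\zeta=\operatorname{diag}(\zeta_j)$.

\begin{lemma}\label{L:gamma}
There is $\gamma=\gamma(M)\simeq1$ such that
\[
\|e^{t\cA(\kappa)}\|\lesssim\la t\ra^Ce^{\gamma t}\qquad\text{for all }t\ge0\text{ and }\kappa\in\R .
\]
For some $|\kappa_0|\le L^C$, the operator $\cA(\kappa_0)$ has an eigenvalue with real part $\gamma$.
\end{lemma}

\begin{proof}
Write $\cA(\kappa)=\mathcal S+\mathcal K$, where $\mathcal K$ is the term containing $X$. Then $\mathcal S$ is skew-adjoint, while $\mathcal K$ has rank at most $n^2$ and norm $O(1)$. If $(-i\lambda-\mathcal S)z$ equals the source term generated by a given matrix $X$, then $X_j=z_ja_j^*+a_jz_j^*$ satisfies
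\[
(\lambda-2\kappa\zeta_j-\ad\Omega)X_j=2[D(X),a_ja_j^*].
\]
Thus the perturbation determinant at $-i\lambda$ is
\[
\mathsf d_\kappa(\lambda)=\det\Bigl(1+2\sum_j(\lambda-2\kappa\zeta_j-\ad\Omega)^{-1}\ad(a_ja_j^*)D\Bigr).
\]
Let $\gamma$ be the supremum of $\Im\lambda$ over the zeros of all the functions $\mathsf d_\kappa$. Since $\mathsf d_1\to\mathsf d$ as $L\to\infty$, Lemma~\ref{L:streams} gives $\gamma\gtrsim1$. Also $|\mathsf d_\kappa|\ge\frac12$ when $\Im\lambda\ge C_1$, for a large constant $C_1$, so $\gamma\lesssim1$. When $\Im\lambda\ge\gamma/2$, the separation of the $\zeta_j$ bounds the sum in $\mathsf d_\kappa$ by $O(L^{-1}+L^C/|\kappa|)$. Hence the supremum is attained at some $|\kappa_0|\le L^C$.

For real $\mu$, the function $\mathsf d_\kappa$ is $O(1)$ on the disc with center $\mu+iC_1$ and radius $C_1-\gamma/2$. By Jensen's formula, it has $O(1)$ zeros in the concentric disc of radius $C_1-3\gamma/4$. Dividing by their Blaschke product and applying Harnack's inequality, we get $|\mathsf d_\kappa(\mu+i\gamma+i\epsilon)|\gtrsim\epsilon^C$ for $0<\epsilon\le1$. By Cramer's rule, the resolvent of $\cA(\kappa)$ is $O(\epsilon^{-C})$ on the line with real part $\gamma+\epsilon$.

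By Plancherel, the Duhamel operator of $\cA(\kappa)$ then has norm $O(\epsilon^{-C})$ on $e^{(\gamma+\epsilon)t}L^2(0,\infty)$. Applying it to $\mathcal Ke^{t\mathcal S}z$ bounds $e^{t\cA(\kappa)}z$ in this space. Duhamel's formula based on $e^{t\mathcal S}$ now gives $\|e^{t\cA(\kappa)}\|\lesssim\epsilon^{-C}e^{(\gamma+\epsilon)t}$. Take $\epsilon=\la t\ra^{-1}$.
\end{proof}

\subsection{A localized approximate solution}
We work on $[0,T]$, where $T=\gamma^{-1}\log\Lambda\simeq_K\log M$.

On vectors $z_{(\ell,p)}$ that are independent of $p$, the operator $\cA$ acts as a fixed operator on $(\C^n)^m$. The orthogonal complement is invariant, and $\cA$ is skew-adjoint there. For $0\le\theta\le1$, we solve $\partial_tz=\theta\cA z+g$ by integrating the unstable spectral component backward from $T$ and the rest forward from $0$. This defines a right inverse whose norm on $L^\infty([0,T])$ is at most $T^C$. Each derivative in $\theta$ costs a further factor $O(T)$.

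Using this inverse with $\theta=1$ and the contraction mapping principle, we solve
\begin{equation}\label{ode}
i\partial_tA_j=2D\Bigl(\sum_lA_lA_l^*\Bigr)A_j-\cN(A_j)
\end{equation}
in the form $A_j=e^{-i\omega_jt}(a_j+c_j(t))$ with $|c(t)|\le L^{-1/2}$. Indeed, on this ball the equation is $\partial_tc=\cA c+O(1/L)$, and the error term has Lipschitz constant $O(L^{-1/2})$.

Introduce $y=x/M^2$ and $\vartheta_j=M\zeta_jx-M^2\zeta_j^2t$. For $u=\Phi(t,y,\vartheta)$, the expression $\Box u-\cN(u)$ equals
\[
\mathcal F(\Phi):=\bigl(i\partial_t+M^2\varrho+2M^{-1}(\zeta\cdot\partial_\vartheta)\partial_y+M^{-4}\partial_y^2\bigr)\Phi-\cN(\Phi),
\]
where $\varrho$ multiplies $e^{i\beta\cdot\vartheta}$ by $\varrho_\beta$. Let $\pi$ be the projection onto the harmonics $e^{i\vartheta_j}$. By \eqref{ode}, the function
\[
\Phi^0=\sum_je^{i\vartheta_j}\alpha_j,\qquad\alpha_j(t,y)=\chi(y)A_j\bigl(\chi(y)^2t\bigr),
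\]
satisfies $i\partial_t\Phi^0=\pi\cN(\Phi^0)$. Note that $|\alpha_j|^2\lesssim1/L$.

Call $\sum_\beta G_\beta(t,y)e^{i\beta\cdot\vartheta}$ \emph{tame} if the sum runs over $\sum\beta_j=1$ with $|\beta|_1=O(1)$, the coefficients are supported in $|y|\le2$, and they and each of their derivatives are bounded by $M^{o(1)}$. By \eqref{nonres}, the operator $\varrho^{-1}(1-\pi)$ preserves this class.

In the variables $e^{i\chi^2\omega_jt}z_j$, the equation $(i\partial_t-\pi\cV_{\Phi^0})\sum e^{i\vartheta_j}z_j=0$ has generator $\chi^2\cA+O(L^{-1/2})$. For tame $G$, the right inverse above and a Neumann series therefore give a tame $Z_0=\pi Z_0$ with $(i\partial_t-\pi\cV_{\Phi^0})Z_0=\pi G$. Put
\[
Z=Z_0+M^{-2}\varrho^{-1}(1-\pi)(G+\cV_{\Phi^0}Z_0).
\]
If $M(\Phi-\Phi^0)$ is tame and $\mathcal F(\Phi)=M^{-q}G$ with $q\ge1$, then $M^{q+1}\mathcal F(\Phi-M^{-q}Z)$ is tame. We may start this iteration with $q=1$ and $\Phi=\Phi^0+M^{-2}\varrho^{-1}(1-\pi)\cN(\Phi^0)$.

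Let $U^0(t,x)$ be the function given by $\Phi^0$. For each fixed $q$, we have found a smooth function $U^{\rm app}$, compactly supported in $x$ and of size $M^2$, with
\begin{equation}\label{app}
|U^{\rm app}-U^0|\le M^{-1+o(1)},\qquad\|\Box U^{\rm app}-\cN(U^{\rm app})\|_{L^1L^2}\le M^{-q}.
\end{equation}

\subsection{The rate of growth}

\begin{lemma}\label{L:rate}
On $[0,T]$ we have $\|\cL_{U^0}(t,\tau)\|\le T^Ce^{\gamma|t-\tau|}$. Moreover, $\|\cL_{U^0}(T,0)\|\ge\Lambda/2$.
\end{lemma}

\begin{proof}
By \eqref{sympl} we may take $t\ge\tau$. Given $f$ with $\|f\|\le1$, we construct $z$ so that
\begin{equation}\label{param}
\begin{gathered}
\|z(\tau)-f\|\lesssim L^{-1/2},\qquad\|z(t)\|\le T^Ce^{\gamma(t-\tau)},\\
\|(\Box-\cV_{U^0})z(t)\|\lesssim L^{-1/2}e^{\gamma(t-\tau)}.
\end{gathered}
\end{equation}
By Duhamel's formula, the finite number $\mathcal M=\sup e^{-\gamma(t-\tau)}\|\cL_{U^0}(t,\tau)\|$ then obeys $\mathcal M\le T^C+CTL^{-1/2}\mathcal M$, which gives the upper bound.

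Let $\xi_j=M\zeta_j$ and $\mathcal I_j=\{|\xi-\xi_j|\le M^{-1/2}\}$. Note that $|\xi_j-\xi_l|\ge M^{1-o(1)}$ for $j\ne l$. It suffices to treat two cases.

\emph{Case 1: $\widehat f$ is supported in $\bigcup\mathcal I_j$.} Write $f=\sum e^{i\vartheta_j(\tau)}z_j(\tau)$ accordingly, and solve
\[
i(\partial_t+2M\zeta_j\partial_x)z_j=\text{the coefficient of }e^{i\vartheta_j}\text{ in }\cV_{\Phi^0}\textstyle\sum_le^{i\vartheta_l}z_l .
\]
In the variables $\mathbf z=(e^{i\chi^2\omega_jt}z_j)_j$, this is
\begin{equation}\label{hyp}
\partial_t\mathbf z+2M\zeta\partial_x\mathbf z=\bigl(\chi(x/M^2)^2\cA+O(L^{-1/2})\bigr)\mathbf z .
\end{equation}
Cut the data into pieces supported on disjoint intervals of length $M^{3/2}$. The propagation speed is $O(M)$, so each piece stays within the triple of its interval. There $\chi^2$ is a constant in $[0,1]$ up to an error $O(M^{-1/2})$. Lemma~\ref{L:gamma}, the Fourier transform, and the Dyson series give $\|\mathbf z(t)\|\le T^Ce^{\gamma(t-\tau)}\|\mathbf z(\tau)\|$. Differentiating the equation in $x$ then yields
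\begin{equation}\label{der}
\|\partial_x^qz_j(t)\|\le M^{-q/2+o(1)}e^{\gamma(t-\tau)}\qquad\text{for }q=1,2 .
\end{equation}
Let $Z_0=\sum e^{i\vartheta_j}z_j$ and $z=Z_0+M^{-2}\varrho^{-1}(1-\pi)\cV_{\Phi^0}Z_0$. By \eqref{der}, the bounds \eqref{param} hold, even with $M^{-1+o(1)}$ in place of $L^{-1/2}$.

\emph{Case 2: $\widehat f$ vanishes on $\bigcup\mathcal I_j$.} Let $z'$ solve $\Box z'=2D(\sum\alpha_j\alpha_j^*)z'$ with $z'(\tau)=f$. This flow is unitary. Put $\theta(\xi)=1-\sum_j\chi(2M^{1/2}(\xi-\xi_j))$. The commutator of $\theta(-i\partial_x)$ with the potential has norm at most $M^{-3/2+o(1)}$, so $\|z'-\theta(-i\partial_x)z'\|\le M^{-1}$.

The terms of $\cV_{U^0}z'$ that remain are
\[
2e^{i(\vartheta_j-\vartheta_l)}\{\alpha_j,\alpha_l,z'\}\quad(j\ne l),\qquad e^{i(\vartheta_j+\vartheta_l)}\{\alpha_j,z',\alpha_l\}.
\]
If the $\alpha_j$ were constant and $z'$ were a free wave of frequency $\xi$, then $\Box$ would multiply these terms by
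\[
\phi(\xi)=-2(\xi_j-\xi_l)(\xi-\xi_l)\quad\text{and}\quad\phi(\xi)=-2(\xi-\xi_j)(\xi-\xi_l),
\]
respectively. For each term, we add to $z'$ a corrector given by the same expression with $z'$ replaced by $\mathsf m(-i\partial_x)z'$. Here $\mathsf m=\theta/\phi$ if $j\ne l$, and $\mathsf m=1_{|\xi-\xi_j|>M^{1/2}}/\phi$ if $j=l$. In all cases
\[
(M+|\xi|)|\mathsf m(\xi)|\le M^{1/2+o(1)}.
\]
Hence the correctors and the new errors that they create are at most $M^{-1/2+o(1)}$ in $L^2$. The uncorrected parts of the terms with $j=l$ total at most
\[
CL^{-1}\sum_j\|\widehat{z'}\|_{L^2(|\xi-\xi_j|\le M^{1/2})}\lesssim L^{-1/2}
\]
by Cauchy--Schwarz. This proves \eqref{param}.

For the lower bound, let $\cA(\kappa_0)\mathbf e=\mu\mathbf e$ with $\Re\mu=\gamma$, and fix $g\ne0$ with $\widehat g\in C_c^\infty$. The function $e^{\mu t+i\kappa_0x/M}g(x/M^{3/2})\mathbf e$ solves the complexification of \eqref{hyp} with relative error $O(L^{-1/2})$. By the upper bound for \eqref{hyp}, the exact solution with the same data grows by the factor $(1+o(1))\Lambda$ over $[0,T]$. Either its real part or its imaginary part, in the sense of the complexification, grows at least as much. That part has data of the kind treated in Case 1, and by \eqref{der} the summands of $Z_0$ are almost orthogonal. Now \eqref{param} and the upper bound give the claim.
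\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:base}]
By \eqref{app} and Lemma~\ref{L:stab}(a), the upper bound of Lemma~\ref{L:rate} also holds for $U^{\rm app}$. Rescale by $u\mapsto Mu(M^2t,Mx)$. This preserves the norms of the propagators, and the time interval now has length $T/M^2\le1/M$.

Let $U$ be the exact solution with the same initial data as $U^{\rm app}$. It has size $M^C$ by Lemma~\ref{L:poly}. If $q$ in \eqref{app} is large in terms of $K$, then Lemma~\ref{L:stab}(b) and \eqref{app} give $\int\|\cV_U-\cV_{U^0}\|\,dt\le M^{-1/2}$. The result follows from Lemma~\ref{L:rate} and Lemma~\ref{L:stab}(a), the latter applied with $R=T^C$.
\end{proof}

\section{Input and output}\label{S:io}

We now modify these solutions so that they amplify a prescribed rotation and display the result in $Q$. The matrix $B_0$ is that of Lemma~\ref{L:B0}.

\begin{proposition}\label{P:amp}
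There is $c_0\in(0,1)$, depending only on the triple product, with the following property. Let $k\ge10K/c_0$, let $R\le\Lambda\le R^K$, and let $H\in\fp$ with $|H|=1$. Then there is a solution $U$ of type $(\Lambda,R)$ on an interval $I=[t_-,t_+]$ such that $R^{-1}\le|I|\le R^{-c_0}$ and
\[
\Bigl|\Re\int\bigl\la\cL_U(t_+,t_-)\,iHU(t_-),\,D(B_0)U(t_+)\bigr\ra\,dx\Bigr|\ge\Lambda/R .
\]
\end{proposition}

The same lemma will be used at both ends of the interval.

\begin{lemma}\label{L:read}
Let $U$ have type $(\Lambda,R)$ on $[t_-,t_+]$, with $R^C\le\Lambda\le R^{k/10}$. Let $G$ be Hermitian with $|G|\simeq\operatorname{dist}(G,\fs)\simeq1$. Fix $\phi$ with $\|\phi\|\le1$ and a matrix $X$ with $|X|\le1$. For any solution $W$, put
\[
\psi_W(t)=\Lambda^{-1}\cL_W(t,t_-)\bigl(\phi+XW(t_-)\bigr).
\]
If $\|\psi_U(t_+)\|\ge1/R$, then there are $t'\in(t_-,t_+]$ and a solution $W$ of type $(\Lambda,R^C)$ on $[t_-,t']$ such that
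\[
\Bigl|\Re\int\la\psi_W(t'),GW(t')\ra\,dx\Bigr|\ge R^{-C}.
\]
The same holds with the direction of time reversed.
\end{lemma}

\begin{proof}
We modify $U$ a bounded number of times. Each modification replaces $R$ by $R^C$, which the assumption $\Lambda\ge R^C$ permits. At each stage, \eqref{length} bounds the length of the interval from below. Nothing in the argument depends on the direction of time.

\emph{Step 1: adding fast waves.} Let $q_1,q_2$ be Schwartz functions of size $R^C$ and sufficiently small $L^2$ norm. Let $M$ be a large fixed power of $R$. We claim that there is a solution $W$ of type $(\Lambda,M^C)$ with
\begin{equation}\label{pump}
\begin{gathered}
\|W(t_+)-U(t_+)-e^{iMx}q_1-e^{2iMx}q_2\|_{L^2\cap L^\infty}\le R^CM^{-1/2},\\
\|\psi_W(t_+)-\psi_U(t_+)\|\le R^CM^{-1/6}.
\end{gathered}
\end{equation}
The exponents $C$ here do not depend on the choice of $M$.

Let $p_j$ be the solution with $p_j(t_+)=q_j$. By \eqref{lin}, $\int\|p_j\|_{L^\infty}^2dt\le1$. Put $U'=U+\cG_{M,t_+}p_1+\cG_{2M,t_+}p_2$ and $t_0=t_+-M^{-1/2}$. Let $W$ be the solution with $W(t_0)=U'(t_0)$. It has size $M^C$ by Lemma~\ref{L:poly}.

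On $[t_-,t_0]$, Lemma~\ref{L:far} applies with $d=M^{1/2}$. Lemma~\ref{L:stab}(b) then gives $\|W-U'\|_S+\int\|\cV_W-\cV_{U'}\|\,dt\le\Lambda^{-8}$ on this interval.

On $[t_0,t_+]$, we use the algebra norm $\|\widehat f\|_{L^1\cap L^2}$, which is invariant under boosts and under the free flow. In this norm, $W$ and each summand of $U'$ stay within $R^CM^{-1/2}$ of their free evolutions. This is the first bound in \eqref{pump}. Likewise, $\cL_W$ and $\cL_U$ are within $R^CM^{-1/2}$ of the free propagator on this interval. Altogether,
\[
\|\cL_W(t,\tau)-\cL_U(t,\tau)\|\le R^C(1+M^{-1/6}\Lambda_{t,\tau})\qquad\text{on }[t_-,t_+].
\]
This and the bound involving $X$ in Lemma~\ref{L:far} prove the claim.

\emph{Step 2: two observations.} Write $\psi=\psi_U(t_+)$, so that $\|\psi\|\le R^C$. Suppose that $\|\la\psi,y\ra\|\ge R^{-C}$ for a vector $y$ with $|y|\lesssim1$. By Lemma~\ref{L:loc}, there is $d=R^C$ such that $1_{|x|>d}\psi$ and $P_{>d}\psi$ are much smaller than this. By Plancherel, there is then $|\xi_0|\le2d$ with
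\begin{equation}\label{test}
\Bigl|\int\la\psi,y\ra\,\bar g\,dx\Bigr|\ge R^{-C},\qquad\text{where}\quad g(x)=e^{i\xi_0x}\chi(x/d).
\end{equation}

Second, if a function $Y(t)$ obeys $|Y'(t_+)|\ge R^{-C}$ and $|Y''|\le R^C$, then Taylor's theorem gives $|Y(t')|\ge R^{-C}$ for some $t'\in(t_-,t_+]$. For the functions $Y$ below, the bound on $Y''$ follows from the size of $W$ and the bounds on $\psi_W$ in $L^2$ and on $\partial_t\psi_W$ in $H^{-2}$.

\emph{Step 3: changing polarization.} Suppose that $\|\la\psi,D(bb^*)y\ra\|\ge R^{-C}$, with $|b|,|y|\lesssim1$. We find $W$ and $t'$ with $\|\la\psi_W(t'),y\ra\|\ge R^{-C}$.

Choose $g$ as in \eqref{test} for the vector $D(bb^*)y$. Apply Step 1 with $q_1=\mu d^{-1}\chi(x/2d)b$ and $q_2=0$, for each $\mu\in\{0,\pm1,\pm i\}$. The function $Y(t)=\int\la\psi_W(t),y\ra\bar g\,dx$ obeys
\[
iY'=\int\la\cV_W\psi_W,y\ra\bar g-\la\psi_W,y\ra\bar g''\,dx .
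\]
By \eqref{pump}, the average of $iY'(t_+)$ over the four nonzero values of $\mu$, minus its value at $\mu=0$, is
\[
2d^{-2}\int\la\psi,D(bb^*)y\ra\bar g\,dx+O(R^CM^{-1/6}).
\]
If $M$ is a large enough power of $R$, one of the five choices therefore has $|Y'(t_+)|\ge R^{-C}$. Step 2 supplies $t'$.

\emph{Step 4: conclusion.} Recall \eqref{TH}. As $\operatorname{dist}(G,\fs)\simeq1$, there is a unit vector $a$ such that $y=T_G(a)$ has $|y|\simeq1$. By irreducibility and Burnside's theorem, a fixed finite set of products of matrices $D(bb^*)$ spans all matrices. For one of these products, say $\Xi$, we have $\|\la\psi,\Xi y\ra\|\gtrsim1/R$. Use Step 3 to remove the factors of $\Xi$ one at a time, renaming $W$ and $t'$ as $U$ and $t_+$. We arrive at $\|\la\psi,y\ra\|\ge R^{-C}$.

Choose $g$ as in \eqref{test}. Apply Step 1 with $q_1=\mu_1d^{-1}\chi(x/2d)a$ and $q_2=\mu_2d^{-1}\bar ga$, where $|\mu_1|=|\mu_2|=1$. Let $Y(t)=\Re\int\la\psi_W,GW\ra\,dx$. Using the symmetry of $\cV_W$, we compute
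\[
Y'=\Re\int\bigl\la\psi_W,\cV_W(iGW)-iG\cN(W)\bigr\ra\,dx=\Re\int\la\psi_W,T_G(W)\ra\,dx .
\]
By \eqref{pump}, $Y'(t_+)$ equals a trigonometric polynomial in $(\mu_1,\mu_2)$, up to an error $O(R^CM^{-1/6})$. Its coefficient of $\bar\mu_1^2\mu_2$ is $\frac12d^{-3}\int\la\psi,y\ra\bar g\,dx$. Hence $|Y'(t_+)|\ge R^{-C}$ for some choice of $\mu_1,\mu_2$, and Step 2 completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:amp}]
Start from Proposition~\ref{P:base} with $M=R^{c_0}$ and with $K/c_0$ in place of $K$. By \eqref{sympl}, there is a unit vector $\phi$ with $\|\cL_U(t_-,t_+)\phi\|\ge\Lambda/5$. Apply Lemma~\ref{L:read} backward in time, with $X=0$ and $G=H$. By \eqref{sympl} again, the new solution satisfies $\|\cL_U(t_+,t_-)iHU(t_-)\|\ge\Lambda M^{-C}$ on its interval. Now apply Lemma~\ref{L:read} forward in time, with $\phi=0$, $X=iH$, and $G=D(B_0)$. The result follows if $c_0$ is small; the lower bound on $|I|$ comes from \eqref{length}.
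\end{proof}

\section{Collision with a fast wave packet}\label{S:link}

The next result makes no stability assumption on either wave. To avoid exponential losses, we continually return the smooth, localized part of the error to the two waves, where Lemma~\ref{L:poly} controls it.

\begin{proposition}\label{P:link}
Let $v_0,w_0$ have size $R$, let $N\ge R^C$, and let $0\le t_0\le t_*-N^{-1/2}$ with $t_*\le\frac12$. Write $\cG=\cG_{N,t_*}$. Let $u$ be an $N^{-2}$-solution on $[t_0,1]$ with $\|u(t_0)-v_0-(\cG w_0)(t_0)\|\le N^{-2}$. Then there are functions $v,w$ with $v(t_0)=v_0$ and $w(t_0)=w_0$ such that, on $[t_0,1]$,
\begin{gather}
\|v\|_{\Sigma^2}+\|w\|_{\Sigma^2}+\|\partial_tv\|+\|\partial_tw\|\le R^C,\label{vw}\\
\|u-v-\cG w\|\le R^C/N.\label{rem}
\end{gather}
Moreover, $v$ is an $N^{-7/6}$-solution on $[t_0,t_*]$, and
\begin{equation}\label{kick}
u'(t):=v(t)-\tfrac iN\,e^{i(t-t_*)\partial_x^2}\,Q(w(t_*))\,v(t_*)
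\end{equation}
is an $N^{-7/6}$-solution on $[t_*,1]$.
\end{proposition}

\begin{proof}
Translate time so that $t_*=0$, and put $B=N^{2/5}$. With $W=\cG w$ and $r=u-v-W$, define $v$ and $w$ by
\begin{equation}\label{split}
\Box v=\cN(v)+P_{\le B}\cV_vr,\qquad\Box w=\cN(w)+P_{\le B}\cV_w\cG^{-1}r .
\end{equation}
Given $u$, this system is locally well-posed in $\Sigma^2\times\Sigma^2$, because
\[
\|P_{\le B}\cV_vr\|_{\Sigma^2}\lesssim B^2\|v\|_{\Sigma^2}^2\|r\|.
\]
As long as $\|r\|_S\le N^{-9/10}$, Lemma~\ref{L:poly} and a continuity argument show that the forcing terms have $\Sigma^2$ norm at most one and that \eqref{vw} holds.

The remainder solves
\[
\Box r=\mathcal J+P_{>B}\cV_vr+\cG P_{>B}\cV_w\cG^{-1}r+E,\qquad\mathcal J=\cV_vW+\cV_Wv,
\]
where
\[
|E|\lesssim|\Box u-\cN(u)|+|v||W||r|+(|v|+|W|+|r|)|r|^2 .
\]
By \eqref{vw},
\begin{equation}\label{overlap}
\bigl\||v||W|\bigr\|+\|\mathcal J\|\le R^C\la Nt\ra^{-2}.
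\end{equation}
With \eqref{lin}, this gives $\|E\|_{L^1L^2}\lesssim N^{-2}+R^CN^{-3/4}\|r\|_S$.

Next, split $r$ at frequency $B/8$. For the high part, use \eqref{kato} and $\la x\ra|v|^2\le R^C$. For the low part, use $\|P_{>B/8}(v_jv_l)\|_{L^\infty}\lesssim B^{-1}\|v\|_{H^2}^2$ and the same bound for $v_j\bar v_l$. We obtain
\begin{equation}\label{high}
\|P_{>B}\cV_vr\|_{L^1L^2}\le R^CB^{-1/2}\|r\|_S=R^CN^{-1/5}\|r\|_S .
\end{equation}
By Galilei invariance, the term involving $w$ obeys the same bound. Therefore, with $r_0=-i\int_{t_0}^te^{i(t-\tau)\partial_x^2}\mathcal J(\tau)\,d\tau$,
\begin{equation}\label{r0}
\|r\|_S\le R^C/N,\qquad\|r-r_0\|_S\le R^CN^{-6/5}.
\end{equation}
This closes the bootstrap and proves \eqref{vw} and \eqref{rem}.

Let $r_*=-\frac iN1_{t>0}\,e^{it\partial_x^2}Q(w(0))v(0)$. We claim that
\begin{equation}\label{rstar}
\|\la x\ra^{-1}(r_0-r_*)\|_{L^2_{t,x}}\le R^CN^{-4/3}.
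\end{equation}
Apart from $\mathcal J_0=2D(WW^*)v$, each term of $\mathcal J$ has the form $e^{ijNx}g$ with $j\in\{-1,1,2\}$ and $\|g\|_{H^2}\le R^C$. Interpolating with \eqref{overlap} gives $\|g(\tau)\|_{H^{1/2}}\le R^C\la N\tau\ra^{-3/2}$. By \eqref{kato} and Minkowski's inequality, the contribution of such a term to \eqref{rstar} is
\[
\lesssim N^{-1/2}\int\|g(\tau)\|_{H^{1/2}}\,d\tau\le R^CN^{-3/2}.
\]

To treat $\mathcal J_0$, put $h=N^{-2/3}$. By \eqref{overlap}, the source times $|\tau|>h$ contribute at most $R^CN^{-2}h^{-1}$, and the observation times $|t|\le h$ contribute at most $R^CN^{-1}h^{1/2}$. Both equal $R^CN^{-4/3}$. For $|\tau|\le h$, the bounds \eqref{vw} give
\[
e^{-i\tau\partial_x^2}\mathcal J_0(\tau)=2D(ww^*)(0,x-2N\tau)\,v(0,x)+O_{L^2}(R^Ch).
\]
The main term here also obeys the bound in \eqref{overlap}, and its integral over $\tau\in\R$ is $N^{-1}Q(w(0))v(0)$. This proves \eqref{rstar}.

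Combining \eqref{split} with \eqref{high}--\eqref{rstar}, we find
\[
\Box v=\cN(v)+\cV_vr_*+O_{L^1L^2}(R^CN^{-6/5})=\cN(v+r_*)+O_{L^1L^2}(R^CN^{-6/5}).
\]
As $R^CN^{-6/5}\le N^{-7/6}$, this is the last assertion.
\end{proof}

\section{Ill-posedness below $L^2$}\label{S:ill}

\begin{proof}[Proof of Theorem~\ref{T:main}]
We may assume $-1\le s<0$. Choose $A$ large in terms of the triple product, then $A_1$ large in terms of $A$ and $s$, and then $A_2$ large in terms of $A_1$. Put $K=2A_1A_2$ and fix $k\ge10K/c_0$. Finally, choose $R_0$ large in terms of all these parameters, $f$, and $\varepsilon$. Define
\[
R_{j+1}=R_j^{A_2},\qquad N_j=R_j^{A_1},\qquad\nu_j=R_{j+1}^{-A-2}N_{j+1}^{-1}.
\]
Fix $J\ge1$. The objects below depend on $J$, but the estimates do not.

\emph{Step 1: the amplifiers.} Write $H^\perp$ for the component of $H$ in $\fp$. Put $t_{J+1}=0$ and $H_{J+1}=B_0/N_{J+1}$. For $j=J,\dots,1$, suppose that we have a time $t_{j+1}$ and a Hermitian matrix $H_{j+1}$ with
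\begin{equation}\label{H}
|H_{j+1}|\le1/N_{j+1},\qquad\eta_j:=|H_{j+1}^\perp|\ge R_{j+1}\nu_j .
\end{equation}
Then $\Lambda_j:=R_j^{-A}/\eta_j$ lies in $[R_j,R_j^K]$. Proposition~\ref{P:amp}, applied to $H_{j+1}^\perp/\eta_j$, gives a solution $U_j$ of type $(\Lambda_j,R_j)$. Translate its interval to $I_j=[t_{j+1},t_j]$. The function
\[
z_j(t)=\cL_{U_j}(t,t_{j+1})\bigl(-iH_{j+1}^\perp U_j(t_{j+1})\bigr)
\]
satisfies
\begin{equation}\label{z}
\|z_j\|\le R_j^{2-A},\qquad\Bigl|\Re\int\la z_j(t_j),D(B_0)U_j(t_j)\ra\,dx\Bigr|\ge R_j^{-A-1}.
\end{equation}
Define
\[
H_j=N_j^{-1}\int D(z_jU_j^*+U_jz_j^*)(t_j)\,dx .
\]
The real part appearing in \eqref{z} equals $\frac12N_j\tr(B_0H_j)$. As $B_0\in\fp$, it follows that \eqref{H} holds at the next level. Note that $t_j\le2R_j^{-c_0}$.

\emph{Step 2: the initial data.} Let $\cG_j=\cG_{N_j,t_j}$, $Q_j=Q(U_j(t_j))$, and $f_0=f$. For $j=1,\dots,J$, let $Y_j$ be the solution with
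\[
Y_j(t_j)=e^{iQ_j/N_j}f_{j-1},\qquad\text{and put}\qquad f_j=(Y_j+\cG_jU_j)(t_{j+1}).
\]
The factor $e^{iQ_j/N_j}$ compensates in advance for the collision with $\cG_jU_j$.

By induction and Lemma~\ref{L:poly}, $Y_j$ has size $N_{j-1}^C\le R_j^{c_0/10}$ and $f_j$ has size $N_j^2$. Since $|I_j|\le R_j^{-c_0}$, it follows that
\begin{equation}\label{frozen}
\int_{I_j}\|Y_j\|_{L^\infty}^2dt\le1,\qquad\sup_{t\in I_j}\|Y_j(t)-f_{j-1}\|_{H^1}\le R_j^{-c_0/3}.
\end{equation}
For $\sigma\in\{0,1\}$, let $u^{\sigma,J}$ be the Schwartz solution with initial data $e^{-i\sigma H_{J+1}}f_J$.

\emph{Step 3: the cascade.} Fix $\sigma$ and put $u_J=u^{\sigma,J}$. We construct $\nu_j$-solutions $u_j$ on $[t_{j+1},1]$, for decreasing $j$, such that
\begin{equation}\label{ind}
\|u_j(t_{j+1})-e^{-i\sigma H_{j+1}}f_j\|\le\nu_j .
\end{equation}
Suppose that $u_j$ is given. We drop the index $j$ from $R$, $N$, $\Lambda$, $U$, $Y$, $z$, and $\cG$. Error terms are measured in $L^2$.

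By \eqref{H} and \eqref{ind}, Proposition~\ref{P:link} applies to $u_j$ with $t_*=t_j$, $v_0=Y(t_{j+1})$, and $w_0=U(t_{j+1})$. Let $v_j,w_j$ be the resulting functions, and let $u_{j-1}$ be the function \eqref{kick}. It is a $\nu_{j-1}$-solution because $N^{-7/6}\le\nu_{j-1}$. By \eqref{frozen} and Lemma~\ref{L:stab}(b) with gain $1$,
\begin{equation}\label{vY}
v_j=Y+O(R^CN^{-7/6})\quad\text{on }I_j .
\end{equation}
Consequently,
\begin{equation}\label{next}
u_{j-1}(t_j)=\Bigl(1-\tfrac iN\bigl[Q(w_j(t_j))-Q_j\bigr]\Bigr)f_{j-1}+O(R^CN^{-7/6}).
\end{equation}

To identify $w_j(t_j)$, we work in the frame of the fast packet until the time $t'=t_j-N^{-1/2}$. Lemma~\ref{L:far} applies with $d=N^{1/2}$ to $U'=U+\cG^{-1}Y$. In particular, $U'$ is a $\nu_j$-solution on $[t_{j+1},t']$. As $H_{j+1}-H_{j+1}^\perp\in\fs$, the function
\[
\tilde u=e^{i\sigma(H_{j+1}-H_{j+1}^\perp)}\cG^{-1}u_j
\]
is also a $\nu_j$-solution. By \eqref{H} and \eqref{ind},
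\[
\tilde u(t_{j+1})=(1-i\sigma H_{j+1}^\perp)U'(t_{j+1})+O(\nu_j).
\]
Recall that $\Lambda\eta_j=R^{-A}$ and $\Lambda\nu_j\le R_{j+1}^{-1}$. Lemma~\ref{L:stab}(b), followed by Lemma~\ref{L:far}, yields
\[
\|(\tilde u-U'-\sigma z)(t')\|\le R^C\bigl(R_{j+1}^{-1}+R^{-2A}+\eta_j+N^{-1/6}\bigr)\le R^{C-2A}.
\]
Replacing $\tilde u$ by $\cG^{-1}u_j$ costs at most $R^C/N_{j+1}$. By \eqref{rem} and \eqref{vY}, we deduce that $w_j-U-\sigma z$ is $O(R^{C-2A})$ at time $t'$. Since $\|\Box(w_j-U-\sigma z)\|\le R^C$ and $t_j-t'=N^{-1/2}$, we conclude that
\begin{equation}\label{w}
w_j(t_j)=U(t_j)+\sigma z(t_j)+O(R^{C-2A}).
\end{equation}
Hence $Q(w_j(t_j))=Q_j+\sigma NH_j+O(R^{C-2A})$. Inserting this in \eqref{next} gives
\[
\|u_{j-1}(t_j)-e^{-i\sigma H_j}f_{j-1}\|\le R^{C-2A}N^{-1}+R^CN^{-7/6}\le\nu_{j-1}.
\]
This completes the induction.

\emph{Step 4: the solutions stay apart.} The inequality $\la m\ra^s\lesssim N^s\la m-N\ra$ and \eqref{vw} give
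\begin{equation}\label{small}
\|\cG_jw_j(t)\|_{H^s}\lesssim\|\cG_jw_j(t)\|_{M^{s,2}_1}\lesssim N_j^s\|w_j(t)\|_{H^2}\le R_j^{-2}.
\end{equation}
By \eqref{rem} and \eqref{kick}, $\|u_j-u_{j-1}\|_{H^s}\lesssim R_j^{-2}$ on $[t_j,1]$. Summing, we obtain
\begin{equation}\label{tail}
\|u^{\sigma,J}-u_j\|_{H^s}\le R_{j+1}^{-1}\quad\text{on }[t_{j+1},1].
\end{equation}
By \eqref{rem}, \eqref{vY}, and \eqref{w}, the values of $u_j(t_j)$ for $\sigma=1$ and $\sigma=0$ differ by $(\cG_jz_j)(t_j)+O(R_j^{C-2A})$. Test this against $D(B_0)(\cG_jU_j)(t_j)$, which has $H^1$ norm at most $N_j^2$. From \eqref{z} and \eqref{tail}, we get
\begin{equation}\label{apart}
\sup_{0\le t\le2R_j^{-c_0}}\|u^{1,J}(t)-u^{0,J}(t)\|_{H^s}\ge N_j^{-3}\qquad\text{for all }J\ge j\ge1 .
\end{equation}

\emph{Step 5: compactness.} By \eqref{frozen}, \eqref{small}, and the embedding $H^1\hookrightarrow M^{0,2}_1$,
\[
\|f_j-f_{j-1}\|_{M^{s,2}_1}\lesssim R_j^{-c_0/3}.
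\]
For fixed $j$ and varying $J$, the function $f_j$ stays in a bounded subset of $\Sigma^2$, which is precompact in $M^{s,2}_1$. Hence the sequence $f_J$ is precompact in $M^{s,2}_1$. It lies within $\varepsilon$ of $f$ when $R_0$ is large. In addition, $H_{J+1}\to0$.

Next, let $g_j=v_j+\cG_jw_j$ on $[t_{j+1},1]$, extended to $[0,t_{j+1}]$ by its initial value $f_j$. For fixed $j$, the bounds \eqref{vw} and the Arzel\`a--Ascoli theorem place $g_j$ in a compact subset of $C([0,1];H^s)$ that does not depend on $J$. For $j\ge2$, we have
\[
\|g_j-g_{j-1}\|_{C([0,1];H^s)}\lesssim R_{j-1}^{-1}.
\]
On $[t_j,1]$ this follows from \eqref{rem}, \eqref{kick}, and \eqref{small}. On $[0,t_j]$ it follows from \eqref{frozen}, \eqref{vY}, and \eqref{small}. Finally, $\|u^{\sigma,J}-g_J\|\le R_J^{-1}$ by \eqref{rem}. Thus the sequence $u^{\sigma,J}$ is precompact in $C([0,1];H^s)$.

Passing to a subsequence gives (i) and (ii). Letting $J\to\infty$ in \eqref{apart} gives (iii).
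\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Main}]
For $s\ge0$, well-posedness follows from Strichartz estimates, conservation of mass, and persistence of regularity, as in \cite{Ts}. Let $s<0$. A nonempty open subset of $M^{s,2}_p$ contains a Schwartz function, and hence a datum $u_0$ as in Theorem~\ref{T:main}. A continuous extension of the solution map at $u_0$ would force $u^0=u^1$ on $[0,\min\{T,1\}]$, contradicting (iii).
\end{proof}

\end{document}
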